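\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\cR}{\mathcal{R}_g}
\newcommand{\cX}{\mathcal{X}_g}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\quot}{/\!\!/}

\title[Serre polynomials of surface group character varieties]{Serre polynomials of character varieties of closed surfaces for all reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Character varieties, Serre polynomial, nilpotent orbits, buildings, mirror symmetry}

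\begin{document}

\begin{abstract}
Let $G$ be any connected complex reductive group and let $\cX G$ be the $G$-character variety of a closed orientable surface of genus $g$. We give a formula for the Serre ($E$-) polynomial of this singular variety, and of each of its polystable strata, in terms of character degrees of finite reductive groups. The main step is a recursion over nilpotent orbits, proved by Morse theory on the building of $G$. We deduce that, for $n$ prime, the Hausel--Thaddeus mirror symmetry identity holds for the irreducible loci of the untwisted $SL_n$- and $PGL_n$-character varieties. We also compute the Serre polynomial and the Euler characteristic for the exceptional group $G_2$ in every genus.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected complex reductive group, let $g\ge1$, and fix a central element $c\in G$ of finite order. Put
\[
\cR G=\Big\{(a_1,b_1,\dots,a_g,b_g)\in G^{2g}:\ \prod_{i=1}^g[a_i,b_i]=c\Big\},\qquad \cX G=\cR G\quot G .
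\]
The main case is $c=1$, where $\cX G$ is the character variety of the fundamental group of a closed surface $\Sigma_g$. Other values of $c$ give the twisted character varieties, and need no extra work.

Serre polynomials of these spaces are among the invariants compared by topological mirror symmetry \cite{HT}. When every representation is irreducible, they are found by counting points over finite fields with Frobenius' character formula \cite{HRV}. In general that formula only counts the points of the quotient \emph{stack}. To reach the variety one must remove the non-semisimple representations, which take values in parabolic subgroups, and the character degrees of finite parabolic subgroups are not known. In this article we overcome this obstacle for every $G$.

For a finite group $K$ with a central element $c$, Frobenius' formula reads
\begin{equation}\label{eq:frob}
N(K):=\frac{|\cR K|}{|K|}=\sum_{\chi\in\operatorname{Irr}K}\frac{\chi(c^{-1})}{\chi(1)}\left(\frac{|K|}{\chi(1)}\right)^{2g-2}.
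\end{equation}
For an algebraic group $H$ over $\Fq$ we write $N(H)=N(H(\Fq))$. If $H$ is connected and reductive, let
\begin{equation}\label{eq:Aconn}
A(H)=\sum_{P=LU}(-1)^{a(P)}\,q^{(2g-2)\dim U}\,N(L),
\end{equation}
where $P$ runs over the standard $\Fq$-parabolic subgroups and $a(P)$ is the $\Fq$-rank of the centre of the Levi factor $L$. The version for disconnected $H$ is \eqref{eq:SA} below. For a nilpotent $\xi\in(\operatorname{Lie}H)(\Fq)$, let $d(\xi)$ be the dimension of its orbit and $C_\xi$ the reductive part of its centralizer. Define $D(H)$, by induction on $\dim H$, by
\begin{equation}\label{eq:D}
D(H)=A(H)-\sum_{\xi\neq0}q^{(g-1)d(\xi)}\,D(C_\xi),
\end{equation}
where $\xi$ runs over the non-zero nilpotent $H(\Fq)$-classes. Only reductive groups enter this definition.

For a Levi subgroup $M\subset G$, put $W_M=N_G(M)/M$ and $\fa_M=X_*(Z(M)^\circ)\otimes\mathbb R$. Each $w\in W_M$ defines an $\Fq$-form $M_w$ of $M$. Let $\mu_w$ be the M\"obius function of the finite poset of $w$-stable Levi subgroups containing $M$, and set
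\begin{equation}\label{eq:kappa}
\kappa(M,w)=\sum_{L\supset M,\ wL=L}\mu_w(M,L)\,\det(1-xw\mid\fa_L).
\end{equation}
We write $e(X)$ for the Serre polynomial of $X$ when it depends only on $x=uv$.

\begin{thm}\label{thm:main}
Let $G$ be a connected complex reductive group. Over the finite fields which are algebras over a suitable finitely generated subring of $\mathbb C$, each $D(M_w)$ is a polynomial in $q$. Setting $q=x$, we have
\[
e(\cX G)=\sum_{[M]}\frac1{|W_M|}\sum_{w\in W_M}\kappa(M,w)\,D(M_w),
\]
where $[M]$ runs over the conjugacy classes of Levi subgroups. If the sum \eqref{eq:kappa} is restricted to one conjugacy class $[L]$, the same formula gives the Serre polynomial of the polystable stratum $\cX^{[L]}G$. In particular, $L=G$ gives that of the irreducible locus $\cX^{irr}G$.
\end{thm}

The key ingredient is that one particular combination of the unknown numbers $N(P)$ can be evaluated, and that no other is needed.

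\begin{thm}\label{thm:rec}
Let $H$ be a connected reductive group over $\Fq$, in characteristic larger than a bound depending on its root system. Then
\[
\sum_P(-1)^{a(P)}N(P)=D(H).
\]
\end{thm}

Florentino, Nozad and Zamora \cite{FNZ1} proved that the irreducible loci of the $SL_n$- and $PGL_n$-character varieties of a free group have the same Serre polynomial. We obtain a counterpart for closed surfaces. Let $\Lambda=H^1(\Sigma_g,\mathbb Z_n)$ act on $\cX SL_n$ by tensor product. For $c=1$ the quotient is the identity component of $\cX PGL_n$.

\begin{thm}\label{thm:mirror}
Let $n$ be prime, $g\ge2$ and $c=1$. Then the Serre polynomial of $\cX^{irr}SL_n$ equals the stringy Serre polynomial of the orbifold $\cX^{irr}SL_n/\Lambda$.
\end{thm}

Section 2 collects the tools, which concern Euler characteristics of cones in buildings. Section 3 expresses the number of points of each stratum through the alternating sums of Theorem \ref{thm:rec}. That theorem is proved in Section 4, and Theorem \ref{thm:main} in Section 5. Section 6 contains the proof of Theorem \ref{thm:mirror}, and Section 7 the computations for $SL_2$ and $G_2$.

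\subsection{Comparison with earlier work}

For $c=1$ and $g\ge2$, the published computations of $e(\cX G)$ that we know of concern groups of types $A_1$ and $A_2$. The case of $SL_2$ is due to Logares, Mu\~noz and Newstead \cite{LMN} in genus two and to Mart\'inez and Mu\~noz \cite{MM} in every genus. Baraglia and Hekmati \cite{BH} treated $GL_n$ and $SL_n$ for $n\le3$; see also the survey \cite{Za}. For general $G$, points have been counted on the character stack, when the centre is connected \cite{BK}, and on generic character varieties of punctured surfaces \cite{KNWG}. Intersection cohomology, which is a different invariant, is studied for $GL_n$ in \cite{DHS}. The Hausel--Thaddeus conjecture was proved for Higgs bundles of coprime rank and degree in \cite{GWZ}, and Mauri \cite{Ma} proved an untwisted version in rank two for intersection cohomology. Theorem \ref{thm:mirror} concerns the ordinary cohomology of the irreducible loci.

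The stratification we use was introduced in \cite{FNZ2} for $GL_n$ and in \cite{GZ} in general. Those papers reduce the problem to irreducible loci, which they leave undetermined for surfaces.

Several ideas in the proof have earlier sources. Section 3 is a version for reductive groups of the Hall algebra inversion of Reineke and Mozgovoy \cite{MR}. For $g=1$ the sum in Theorem \ref{thm:rec} is the equivariant Euler characteristic that occurs in Alperin's conjecture \cite{Th,Mo}, and cancellations among characters of parabolic subgroups of $GL_n(\Fq)$ were used by Olsson and Uno \cite{OU}. The shape of \eqref{eq:D} was suggested by the formulas of Hua \cite{Hu} and Bozec, Schiffmann and Vasserot \cite{BSV} for quivers. The surviving terms are built from the data defining Kawanaka's generalized Gelfand--Graev characters \cite{Ka}. Proposition \ref{prop:poly} adapts the cell decomposition of Mellit \cite{Me}.

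The input of our formula is the list of character degrees of certain finite reductive groups, some of them disconnected. We do not tabulate these for all types, and we make no claim about individual Betti numbers.

\section{Serre polynomials and buildings}

\subsection{Point counts}

The Serre polynomial of a complex variety $X$ is
\[
E(X)=\sum_{k,i,j}(-1)^k h_c^{k,i,j}(X)\,u^iv^j .
\]
We use the following theorem of Katz \cite[Appendix]{HRV}. Suppose that $X$ has a model over a finitely generated ring $\cO\subset\mathbb C$, and that there is a polynomial $f$ with $|X(\Fq)|=f(q)$ for every homomorphism $\cO\to\Fq$. Then $E(X)=f(uv)$.

Let $J$ be an abelian normal subgroup of a finite group $K$. For $\rho\in\cR(K/J)$, choose lifts $\tilde a_i,\tilde b_i\in K$ and put $o(\rho)=c^{-1}\prod[\tilde a_i,\tilde b_i]\in J$. We say that $\rho$ fixes an object if all its entries do.

\begin{lem}\label{lem:lift}
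If $\rho$ fixes a character $\xi$ of $J$, then $\xi(o(\rho))$ does not depend on the lifts, and
\[
N(K)=\frac{|J|^{2g-2}}{|K/J|}\sum_{\rho\in\cR(K/J)}\ \sum_{\xi\text{ fixed by }\rho}\xi(o(\rho)).
\]
If $\xi$ is $K$-invariant, its contribution to the right side is the part of the sum \eqref{eq:frob} over the characters $\chi$ lying above $\xi$.
\end{lem}

\begin{proof}
Changing the lifts by an element of $J^{2g}$ changes $o(\rho)$ by its image under a homomorphism $J^{2g}\to J$. The cokernel is $H^2(\Sigma_g,J)$, which by Poincar\'e duality is the group of coinvariants of $J$. So $\rho$ has $|J|^{2g-1}\sum_\xi\xi(o(\rho))$ lifts to $\cR K$. For the last claim, count the solutions of $\prod[a_i,b_i]=cj$ in $K$ by Frobenius' formula, multiply by $\xi(j)$, and sum over $j\in J$.
\end{proof}

\subsection{The vector building}

Let $H$ be a reductive group over $\Fq$, possibly disconnected, with Frobenius map $F$ and Lie algebra $\fh$. Its vector building $\cV(H)$ is the cone over the spherical building of \cite{CLT}. It is the union of the \emph{apartments} $X_*(T)\otimes\mathbb R$, for $T$ a maximal split torus, where two real cocharacters are identified if they define the same filtration on every representation. There are finitely many apartments, and any two points lie in a common one. A reductive subgroup $C\subset H$ gives an inclusion $\cV(C)\subset\cV(H)$. We fix a rational inner product on cocharacters which is invariant under $H$ and under the Galois group. Then $\cV(H)$ is a CAT(0) space on which $H^F$ acts by isometries. Two points are \emph{opposite} if their sum in some apartment is zero.

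Given $\lambda\in\cV(H)$, choose a real cocharacter representing it. Let $L_\lambda\subset H$ be its centralizer and $\fh=\bigoplus_t\fh_t$ the grading it defines. The stabilizer of $\lambda$ in $H^F$ is the finite group $P_\lambda=L_\lambda^F\ltimes U_\lambda$. It has normal subgroups $U_{\lambda,>1}\subset U_{\lambda,\ge1}\subset U_\lambda$, the rational points of the unipotent groups with Lie algebras $\fh_{>1}\subset\fh_{\geq1}\subset\fh_{>0}$.

The group $U_\lambda$ fixes a neighbourhood of $\lambda$. Hence the points near $\lambda$ are the $\lambda+\epsilon\nu$ with $\nu\in\cV(L_\lambda)$, and $P_{\lambda+\epsilon\nu}$ is the stabilizer of $\nu$ in $P_\lambda$. Here $\epsilon>0$ is always sufficiently small.

We denote by $\chi_c$ the compactly supported Euler characteristic of a semialgebraic set, and by $\int f\,d\chi_c$ the associated integral, for which Fubini's theorem holds. A half-open interval has $\chi_c=0$.

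\begin{lem}\label{lem:cone}
Let $\cK\subset\cV(H)$ be a closed convex polyhedral cone. If some point $\nu_0\in\cK$ has no opposite in $\cK$, then $\chi_c(\cK)=0$.
\end{lem}

\begin{proof}
The segments from non-zero points of $\cK$ to $\nu_0$ avoid the origin. So the unit sphere of $\cK$ is contractible, and $\chi_c(\cK)=1-1=0$.
\end{proof}

For a rational vector $v$ in a representation of $H$, let $m(v,\nu)$ be the smallest $\nu$-weight occurring in $v$, with $m(0,\nu)=\infty$. For $v\ne0$ this is a homogeneous function of $\nu\in\cV(H)$, piecewise linear and concave on each apartment. Stabilizers $H_v$ are given their reduced structure.

\begin{lem}\label{lem:orbit}
Let $\cK=\{\nu\in\cV(H):m(v,\nu)\ge0\}$, with $H$ connected. If the orbit of $v$ is not closed, then $\chi_c(\cK)=0$. If it is closed, then $H_v$ is reductive and $\cK=\cV(H_v)$.
\end{lem}

\begin{proof}
If the orbit is not closed, Kempf \cite{Ke} provides an $\Fq$-cocharacter $\nu_0$ such that $\lim_{t\to0}\nu_0(t)v$ lies in another orbit. The same is then true for every cocharacter representing the point $\nu_0$. If $\nu_0$ had an opposite in $\cK$, one of these would fix $v$. So Lemma \ref{lem:cone} applies.

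A closed orbit is affine, so its stabilizer is reductive. If an $\Fq$-cocharacter $\nu$ lies in $\cK$, the limit lies in the orbit, and therefore equals $uv$ with $u\in U_\nu$ \cite[Theorems 3.1 and 3.3]{BMRT}. Thus $u^{-1}\nu u$ fixes $v$, and $\nu\in\cV(H_v)$. Since rational points are dense in $\cK$, we get $\cK\subset\cV(H_v)$. The converse is clear.
\end{proof}

The next lemma is Morse theory for the distance to the origin.

\begin{lem}\label{lem:morse}
Let $f$ be a function on $\cV(H)$ which is constant on the pieces of a finite polyhedral decomposition. Then
\[
\int_{\cV(H)}f\,d\chi_c=\sum_{\lambda\in\cV(H)}\ \int_{\{\nu\in\cV(L_\lambda):\ (\nu,\lambda)\ge0\}}f(\lambda+\epsilon\nu)\,d\chi_c(\nu),
\]
and only finitely many terms are non-zero.
\end{lem}

\begin{proof}
We may assume that $f$ is the indicator function of a relatively open convex polyhedron $\Pi$ of dimension $d$ in an apartment. For $\lambda\in\overline\Pi$, the $\nu$ with $\lambda+\epsilon\nu\in\Pi$ form a relatively open convex cone of dimension $d$. If $(\cdot,\lambda)$ takes a negative value on this cone, the part where $(\cdot,\lambda)\geq0$ is empty or consists of two cells of dimensions $d$ and $d-1$. It then contributes $0$. Otherwise the contribution is $(-1)^d=\chi_c(\Pi)$. The latter happens for exactly one $\lambda$, the point of $\overline\Pi$ nearest to the origin.
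\end{proof}

\subsection{Two alternating sums}

Let $c\in H^F$ be central in $H$. We define
\begin{equation}\label{eq:SA}
S(H)=\int_{\cV(H)}\frac{|P_\lambda|}{|H^F|}\,N(P_\lambda)\,d\chi_c,\qquad
A(H)=\int_{\cV(H)}\frac{|P_\lambda|}{|H^F|}\,|U_\lambda|^{2g-2}N(L_\lambda)\,d\chi_c .
\end{equation}
For connected $H$, the points with a given parabolic subgroup $P$ form an open cell of dimension $a(P)$. So $A(H)$ is given by \eqref{eq:Aconn}, and $S(H)$ is the left side of Theorem \ref{thm:rec}. In general, exchanging sum and integral gives
\begin{equation}\label{eq:Sfix}
S(H)=\frac1{|H^F|}\sum_{\rho\in\cR H^F}\chi_c\big(\cV(H)^\rho\big).
\end{equation}

\section{The stratification by polystable type}

In this section $G$ is connected, reductive and split over $\Fq$. We recall some facts from \cite[Section 3]{BMR}, which also hold over $\mathbb C$. A tuple $\rho$ in a Levi subgroup $M$ has a closed $M$-orbit if and only if it has a closed $G$-orbit. This is the case if $\rho$ is \emph{$M$-irreducible}, that is, contained in no proper parabolic subgroup of $M$. If $\rho$ has a closed orbit and centralizer $C$, then $M\mapsto Z_M:=Z(M)^\circ$ is a bijection from the Levi subgroups in which $\rho$ is irreducible to the maximal tori of $C$.

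In particular these Levi subgroups are conjugate, and their class is the \emph{polystable type} of $\rho$. This defines the stratification $\cX G=\bigsqcup_{[L]}\cX^{[L]}G$ of \cite{FNZ2,GZ}.

For an $F$-stable Levi subgroup $M$, not necessarily a factor of an $F$-stable parabolic, let $i(M)$ be the number of $M$-irreducible elements of $\cR M^F$. For a connected reductive group $C$, let $\varepsilon(C)$ be $-1$ raised to its $\Fq$-rank.

\begin{prop}\label{prop:two}
With $M$ running over $F$-stable Levi subgroups, we have
\begin{align}
|G^F|\cdot|\cX^{[L]}G(\Fq)|&=\sum_{M\in[L]}|Z_M^F|\;i(M),\label{eq:a}\\
|L^F|\cdot S(L)&=\sum_{M\subset L}\varepsilon(Z_M)\;i(M),\label{eq:b}
\end{align}
where $L$ is $F$-stable in the second formula.
\end{prop}

\begin{proof}
The rational points of the stratum are the $F$-stable closed orbits of type $[L]$. Fix one. The group $G$ acts transitively on the pairs $(\rho,T)$, where $\rho$ is in the orbit and $T$ is a maximal torus of its centralizer. The stabilizer of a pair has identity component $T$; let $\pi$ be its component group. By Lang's theorem, the $G^F$-orbits of rational pairs correspond to the $F$-conjugacy classes in $\pi$. The orbit attached to $w$ has $|G^F|/(|T^F||\pi_w|)$ elements, where $\pi_w$ is the $F$-centralizer of $w$. The numbers $1/|\pi_w|$ add up to $1$, so the sum of $|T^F|$ over all rational pairs is $|G^F|$. Summing over the closed orbits gives \eqref{eq:a}.

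For \eqref{eq:b}, embed $L^{2g}$ as a closed subvariety of a representation. A tuple $\rho$ fixes $\nu$ if and only if $m(\rho,\nu)\ge0$. By Lemma \ref{lem:orbit}, only closed orbits contribute to \eqref{eq:Sfix}. If $C$ is the connected centralizer in $L$ of such a $\rho$, its contribution is
\[
\chi_c(\cV(C))=\varepsilon(C)\,|C^F|_p=\sum_T\varepsilon(T),
\]
where $p$ is the characteristic and $T$ runs over the $F$-stable maximal tori of $C$. The first equality is the formula for the degree of the Steinberg character. The second follows by taking degrees in the expression of the trivial character as an average of Deligne--Lusztig characters \cite[Chapters 6 and 7]{Ca}.
\end{proof}

\begin{thm}\label{thm:strata}
Let $\kappa_{[L]}(M,w)$ be the part of the sum \eqref{eq:kappa} over the class $[L]$, evaluated at $x=q$. Then
\[
|\cX^{[L]}G(\Fq)|=\sum_{[M]}\frac1{|W_M|}\sum_{w\in W_M}\kappa_{[L]}(M,w)\,S(M_w).
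\]
\end{thm}

\begin{proof}
On the poset of $F$-stable Levi subgroups, let $z(M)=\varepsilon(Z_M)|Z_M^F|$ for $M\in[L]$, and $z(M)=0$ otherwise. Let $k$ be the unique function with $\sum_{M'\supset M}k(M')=z(M)$. By \eqref{eq:b} and then \eqref{eq:a},
\[
\sum_Mk(M)\,|M^F|\,S(M)=\sum_M z(M)\,\varepsilon(Z_M)\,i(M)=|G^F|\cdot|\cX^{[L]}G(\Fq)|.
\]
The $G^F$-classes of $F$-stable conjugates of a standard $M$ are the $M_w$, indexed by the conjugacy classes of $W_M$. The class of $M_w$ has $|G^F|/(|M_w^F||C_{W_M}(w)|)$ members. Finally, a torus $T$ twisted by $w$ has $\varepsilon(T)|T^F|=\det(1-qw)$. So M\"obius inversion gives $k(M_w)=\kappa_{[L]}(M,w)$.
\end{proof}

\section{The recursion over nilpotent orbits}

The groups $C_\xi$ may be disconnected, so we prove Theorem \ref{thm:rec} in the following form.

\begin{thm}\label{thm:rec2}
Let $H$ be a possibly disconnected reductive group over $\Fq$, in characteristic larger than a bound depending on its root system. Then
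\[
A(H)=S(H)+\sum_{\xi\ne0}q^{(g-1)d(\xi)}\,S(C_\xi),
\]
where $\xi$ runs over the non-zero nilpotent $H^F$-classes in $\fh^F$. Consequently $S(H)=D(H)$.
\end{thm}

We will write $A(H)$ as the integral of a function which agrees near the origin with the integrand of $S(H)$. Its other critical points will be the Dynkin cocharacters of nilpotent elements, suitably scaled.

\subsection{Critical pairs}

In large characteristic, exponentials of nilpotent elements, the Killing form and $\mathfrak{sl}_2$-triples behave as in characteristic zero. We use the following facts.
\begin{enumerate}
\item Every nilpotent $\xi\in\fh^F\setminus\{0\}$ has an \emph{associated cocharacter} $\tau$ over $\Fq$, the one coming from an $\mathfrak{sl}_2$-triple. The $L_\tau^\circ$-orbit of $\xi$ is open in the space of $\tau$-weight $2$, and $C_\xi$ is the stabilizer of $\xi$ in $L_\tau$. Moreover $\tau/2$ is \emph{optimal}: it is the unique shortest point of the building with $m(\xi,\cdot)\ge1$, and it remains so over $\overline{\mathbb F}_q$. See \cite{Pr,Mc}.
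\item (Kirwan--Ness criterion, see \cite{Ts}.) Let $\lambda$ be a rational multiple of a cocharacter. Let $L_\lambda^\perp$ be the connected normal subgroup of $L_\lambda$ generated by the cocharacters orthogonal to $\lambda$. A vector of pure $\lambda$-weight $1$ has $\lambda$ as its optimal point if and only if $0$ is not in the closure of its $L_\lambda^\perp$-orbit.
\end{enumerate}

Let $\lambda\in\cV(H)\setminus\{0\}$, let $L=L_\lambda$, and let $0\ne\xi\in\fh_{-1}^F$. Call the pair $(\lambda,\xi)$ \emph{critical} if $-2\lambda$ is a cocharacter associated with $\xi$. Put
\[
\cK_\xi=\{\nu\in\cV(L):\ (\nu,\lambda)=0,\ m(\xi,\nu)\ge0\}.
\]

\begin{lem}\label{lem:crit}
If $(\lambda,\xi)$ is not critical, then $\chi_c(\cK_\xi^\Omega)=0$ for every subgroup $\Omega\subset L^F$ fixing $\xi$. If it is critical, then $\cK_\xi=\cV(C_\xi)$.
\end{lem}

\begin{proof}
Suppose first that $m(\xi,\cdot)$ takes a positive value on $\cK_\xi$. It attains its maximum on the unit sphere of $\cK_\xi$ at a single point $\nu_0$: the midpoint of two such points would, by concavity, give a larger value after rescaling. So $\Omega$ fixes $\nu_0$. An opposite of $\nu_0$ has $m<0$, and Lemma \ref{lem:cone} gives $\chi_c(\cK_\xi^\Omega)=0$. The pair is not critical, since $m(\xi,-\lambda+\epsilon\nu_0)$ increases to first order in $\epsilon$ while the norm does not.

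Suppose now that $m(\xi,\nu)\le0$ for all $\nu\in\cV(L)$ orthogonal to $\lambda$. For such $\nu$ we have $m(\xi,\nu-t\lambda)\le t$. So $-\lambda$ is the shortest point of the rational polyhedron $\{m(\xi,\cdot)\ge1\}$ in any apartment of $\cV(L)$, and hence it is rational. By Kempf's theorem over $\Fq$, the closure of $L^\perp\xi$ does not contain $0$. By (2), $-\lambda$ is optimal for $\xi$. By (1), $-2\lambda=u\tau u^{-1}$ for an associated cocharacter $\tau$ and some $u\in U_\tau$. Now $u^{-1}\xi$ has pure $\tau$-weight $2$, and is congruent to $\xi$ modulo higher weights. So $u$ fixes $\xi$, and the pair is critical.

In this case $L^\perp\xi$ is closed. Indeed, let $\xi'$ lie in its closure. The preceding argument, over a finite extension, shows that $-2\lambda$ is associated with $\xi'$. So $\xi$ and $\xi'$ both lie in the open $L^\circ$-orbit of $\fh_{-1}$, and their orbits under the normal subgroup $L^\perp$ have the same dimension.

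Finally, every cocharacter of $C_\xi$ is orthogonal to $\lambda$, since otherwise adding a small multiple of it would shorten $-\lambda$ without changing $m$. So $C_\xi$ and the stabilizer of $\xi$ in $L^\perp$ have the same identity component. Lemma \ref{lem:orbit}, applied to $L^\perp$, gives $\cK_\xi=\cV(C_\xi)$.
\end{proof}

We identify $\fh_{-1}$ with $\fh_{\ge-1}/\fh_{>-1}$, which depends only on the point $\lambda$ and on which $U_\lambda$ acts trivially. By (1), the $H^F$-orbits of critical pairs then correspond bijectively to the non-zero nilpotent $H^F$-classes. The stabilizer of $(\lambda,\xi)$ is $C_\xi^F\ltimes U_\lambda$.

\subsection{Proof of Theorem \ref{thm:rec2}}

Consider the function
\[
f(\lambda)=\frac{|P_\lambda|}{|H^F|}\;|U_{\lambda,>1}|^{2g-2}\;N(P_\lambda/U_{\lambda,>1}),
\]
which is constant on the pieces of a finite polyhedral decomposition of $\cV(H)$.

\emph{Step 1: the integral of $f$ is $A(H)$.} On an open ray $\{t\lambda:t>0\}$, the function $f$ is constant on finitely many intervals $(0,t_1],\dots,(t_{r-1},t_r]$. For $t>t_r$ we have $U_{t\lambda,>1}=U_\lambda$, so $f$ agrees there with the integrand of $A(H)$, which is constant on the ray. The difference of the two functions thus has integral zero on every open ray, and it vanishes at the origin. By Fubini's theorem, $\int f\,d\chi_c=A(H)$.

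\emph{Step 2: the function near a point.} Fix $\lambda$, and put
\[
Q=P_\lambda/U_{\lambda,\ge1},\qquad J=U_{\lambda,\ge1}/U_{\lambda,>1}\cong\fh_1^F .
\]
The Killing form $\langle\,,\rangle$ and a non-trivial additive character of $\Fq$ identify the character group of $J$ with $\fh_{-1}^F$. Let $\lambda'=\lambda+\epsilon\nu$, with $\nu\in\cV(L_\lambda)$. The group $U_{\lambda',>1}$ lies between $U_{\lambda,>1}$ and $U_{\lambda,\ge1}$, and its image in $J$ is the part of positive $\nu$-weight. So $P_{\lambda'}/U_{\lambda',>1}$ is an extension of the stabilizer of $\nu$ in $Q$ by a quotient of $J$. The characters of this quotient are the $\xi\in\fh_{-1}^F$ with $m(\xi,\nu)\geq0$. Lemma \ref{lem:lift} gives
\[
f(\lambda+\epsilon\nu)=\frac{|U_{\lambda,\ge1}|^{2g-1}}{|H^F|}\sum_{(\rho,\xi)}\xi(o(\rho))\cdot\mathbf 1\big[\rho\text{ fixes }\nu\text{ and }m(\xi,\nu)\ge0\big].
\]
Here the sum is over all $\rho\in\cR Q$ and all $\xi\in\fh_{-1}^F$ fixed by $\rho$, and $o(\rho)$ is computed in $P_\lambda/U_{\lambda,>1}$. Only the last factor depends on $\nu$.

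\emph{Step 3: the local terms.} By Step 2, the term of $\lambda$ in Lemma \ref{lem:morse} is
\begin{equation}\label{eq:local}
\frac{|U_{\lambda,\ge1}|^{2g-1}}{|H^F|}\sum_{(\rho,\xi)}\xi(o(\rho))\;\chi_c\big\{\nu\in\cV(L_\lambda)^\rho:\ (\nu,\lambda)\ge0,\ m(\xi,\nu)\ge0\big\}.
\end{equation}
For $\lambda=0$ this is $S(H)$, by \eqref{eq:Sfix}. For $\lambda\ne0$, write $\nu=\nu'+t\lambda$ with $(\nu',\lambda)=0$. The two inequalities become $0\le t\le m(\xi,\nu')$. If $\xi=0$, then $t$ ranges over a closed half-line and the Euler characteristic vanishes. If $\xi\neq0$, the set fibres over $\cK_\xi^\rho$ with compact intervals as fibres. By Lemma \ref{lem:crit}, its Euler characteristic is $\chi_c(\cV(C_\xi)^\rho)$ if $(\lambda,\xi)$ is critical, and zero otherwise.

\emph{Step 4: the critical terms.} Let $(\lambda,\xi)$ be critical. The weights of $\lambda$ lie in $\frac12\mathbb Z$, so $V=U_\lambda/U_{\lambda,\ge1}\cong\fh_{1/2}^F$. The stabilizer of $\xi$ in $Q$ is $C_\xi^F\ltimes V$. The orbit of the pair has $|H^F|/(|C_\xi^F||U_\lambda|)$ elements, and its total contribution to the terms \eqref{eq:local} is
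\begin{equation}\label{eq:orbitterm}
\frac{|U_{\lambda,\ge1}|^{2g-2}}{|C_\xi^F|\,|V|}\int_{\cV(C_\xi)}\ \sum_{\rho\in\cR(K_\nu\ltimes V)}\xi(o(\rho))\ d\chi_c(\nu),
\end{equation}
where $K_\nu$ is the stabilizer of $\nu$ in $C_\xi^F$.

The form $\langle\xi,[v,v']\rangle$ on $V$ is symplectic, because $\operatorname{ad}\xi:\fh_{1/2}\to\fh_{-1/2}$ is bijective. Hence $U_\lambda/U_{\lambda,>1}$ has a unique irreducible representation above $\xi$, of degree $|V|^{1/2}$, which factors through the Heisenberg group of $V$. The group $K_\nu$ acts on this Heisenberg group through $Sp(V)$. So the Weil representation \cite{Ge} provides an extension $\omega$ to $K_\nu\ltimes(U_\lambda/U_{\lambda,>1})$, on which $c$ acts trivially. The irreducible characters of this group above $\xi$ are then the $\omega\otimes\phi$ with $\phi\in\operatorname{Irr}K_\nu$. Their part of the sum \eqref{eq:frob} is $(|J||V|^{1/2})^{2g-2}N(K_\nu)$. By the last claim of Lemma \ref{lem:lift},
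\[
\sum_{\rho\in\cR(K_\nu\ltimes V)}\xi(o(\rho))=|K_\nu|\,|V|^{g}\,N(K_\nu).
\]
Therefore \eqref{eq:orbitterm} equals $(|U_{\lambda,\ge1}|^2|V|)^{g-1}S(C_\xi)$. By $\mathfrak{sl}_2$-theory,
\[
d(\xi)=\dim\fh-\dim\fh_0-\dim\fh_{1/2}=2\dim\fh_{\ge1}+\dim\fh_{1/2},
\]
so this is $q^{(g-1)d(\xi)}S(C_\xi)$. Lemma \ref{lem:morse} now gives the identity. Comparison with \eqref{eq:D} gives $S=D$ by induction on the dimension. \qed

\section{Proof of the main theorem}

It remains to show that the numbers we have found are polynomials in $q$. Let $H$ be a complex reductive group, possibly disconnected, with a central element $c$. Let $\sigma$ be an automorphism of finite order fixing $c$. Choose a model over a finitely generated ring $\cO\subset\mathbb C$, which we enlarge finitely many times. For $\cO\to\Fq$, let $H_\sigma$ be the reduction of $H$ with the twisted Frobenius map $\sigma F$.

\begin{prop}\label{prop:poly}
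For suitable $\cO$, the number $N(H_\sigma)$ is a polynomial in $q$.
\end{prop}

\begin{proof}
Call a variety \emph{Tate} if, for suitable $\cO$, all Frobenius eigenvalues on the compactly supported $\ell$-adic cohomology of its reductions are powers of $q$. A variety stratified by Tate varieties is Tate, and $Y\times\mathbb A^1$ is Tate if and only if $Y$ is.

It is enough to show that $\cR H$ is Tate. Indeed, the trace formula then makes the number of fixed points of $\sigma F$ a polynomial in $q$. Its coefficients are traces of $\sigma$ on the weight-graded pieces of cohomology, which do not depend on the reduction, by generic base change. So $N(H_\sigma)$ is a rational function of $q$. Its values are integers by \eqref{eq:frob}, so it is a polynomial.

Let $B=TU$ be a Borel subgroup of $H^\circ$, and put
\[
Z=\Big\{\rho\in H^{2g}:\ c^{-1}\prod[a_i,b_i]\in U\Big\}.
\]
The Springer sheaf on the unipotent variety contains a shifted Tate twist of the skyscraper sheaf at $1$ as a direct summand \cite{BM}. By proper base change, $H_c^*(\cR H)$ is, up to shift and twist, a summand of $H_c^*(H^\circ\times_BZ)$. Using the Bruhat cells of $H^\circ/B$, it suffices to show that $Z$ is Tate.

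Stratify $Z$ by the Bruhat cells of $H$ containing the $a_i$ and $b_i$. Write $a_i=u_in_iu_i'$ and $b_i=v_im_iv_i'$, with $u_i,u_i',v_i,v_i'\in U$ and with $n_i,m_i$ in fixed cosets of $T$ in $N_H(T)$. Allowing all such expressions multiplies the stratum by an affine space. We have
\[
[a_i,b_i]=u_i\,n_i\,(u_i'v_i)\,m_i\,(v_i'u_i'^{-1})\,n_i^{-1}\,(u_i^{-1}v_i'^{-1})\,m_i^{-1}\,v_i^{-1}.
\]
The element $u_1$, the elements $v_i^{-1}u_{i+1}$ and the terms in parentheses form a system of coordinates on $U^{4g}$. So we are reduced to varieties of the form
\[
Y=\{(s,y_0,\dots,y_l)\in T'\times U^{l+1}:\ y_0\,n_1(s)\,y_1\cdots y_{l-1}\,n_l(s)\,y_l=1\},
\]
where $T'$ is a torus and each $n_j:T'\to N_H(T)$ is a constant times a homomorphism to $T$.

Let $\dot s_\alpha$ represent a simple reflection. If $n_j=n'\dot s_\alpha$ with $n'$ of smaller length, inserting a new variable in $U$ between $n'$ and $\dot s_\alpha$ replaces $Y$ by $Y\times U$. This is because its $\alpha$-component can be absorbed on the left and the rest on the right. So we may assume that each $n_j$ with $j<l$ either normalizes $B$ or is some $\dot s_\alpha$.

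We now argue by induction on $l$, ignoring affine factors. If $l=1$, the equation is $n_1(s)=1$, which defines the empty set or a coset of a diagonalizable group. If $n_{l-1}$ normalizes $B$, absorb $y_{l-1}$ in $y_{l-2}$ and merge $n_{l-1}$ with $n_l$. If $n_{l-1}=\dot s_\alpha$, absorb in $y_{l-2}$ all of $y_{l-1}$ except its root component $u_\alpha(t)$. When $n_l^{-1}\alpha>0$, absorb this component in $y_l$ and merge. When $n_l^{-1}\alpha<0$, merge on the stratum $t=0$. On the stratum $t\ne0$, use
\[
\dot s_\alpha u_\alpha(t)=u_\alpha(-t^{-1})\,\alpha^\vee(-t^{-1})\,u_{-\alpha}(t^{-1}).
\]
The outer factors are absorbed in $y_{l-2}$ and $y_l$. This leaves a variety of the same form over $T'\times\mathbb G_m$, with $l-1$ factors, the last being $\alpha^\vee(-t^{-1})n_l(s)$.
\end{proof}

\begin{cor}\label{cor:poly}
For suitable $\cO$, the numbers $A(H_\sigma)$ and $D(H_\sigma)$ are polynomials in $q$.
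\end{cor}

\begin{proof}
We check that the terms of \eqref{eq:SA} and \eqref{eq:D} are indexed independently of $q$. By Lang's theorem we may assume that $\sigma$ preserves $B$ and $T$. The quotient of the building by $H_\sigma(\Fq)$ is the quotient of the dominant cone in $(X_*(T)\otimes\mathbb R)^\sigma$ by $\pi_0(H)^\sigma$. The groups $L_\lambda$ are the $\sigma$-twists of finitely many complex reductive groups. So $A(H_\sigma)$ is a polynomial.

Given $\varphi:SL_2\to H$, let $C$ and $\widehat C$ be its centralizers in $H$ and in $H\rtimes\langle\sigma\rangle$. By Lang's theorem, the rational classes in the corresponding nilpotent orbit are indexed by the $C$-conjugacy classes of those components of $\widehat C$ which lie in an $H$-conjugate of $H^\circ\sigma$. Their reductive centralizers are the groups $C_{\sigma'}$, where $\sigma'$ is an element of finite order of the component. The claim for $D$ follows by induction on $\dim H$.
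\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a split model of $G$ over $\cO$ and invert the small primes. By \cite{Se}, the ring of invariants defines a model of $\cX G$ whose geometric points are the closed orbits in the fibres. In every fibre, $\cX^{[L]}G$ is the image of $\cR L$ minus the images of $\cR M$ for the Levi subgroups $M\subsetneq L$. So the strata spread out too. Their points are counted by Theorem \ref{thm:strata}, where $S(M_w)=D(M_w)$ by Theorem \ref{thm:rec2}. Each $w$ has a representative of finite order in $N_G(M)$, so these counts are polynomials by Corollary \ref{cor:poly}. Katz's theorem finishes the proof.
\end{proof}

\section{The irreducible loci for $SL_n$ and $PGL_n$}

We prove Theorem \ref{thm:mirror}. Let $n$ be prime, $c=1$ and $Y=\cX^{irr}SL_n$. The action of $\Lambda$ on the smooth variety $Y$ is symplectic, so the stringy Serre polynomial \cite{HT} is
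\[
e_{st}(Y/\Lambda)=\sum_{\gamma\in\Lambda}x^{\frac12\operatorname{codim}Y^\gamma}\,e(Y^\gamma/\Lambda).
\]
Put $\widetilde Y=\cX^{irr}GL_n=(Y\times(\mathbb C^*)^{2g})/\Lambda$. Since $\Lambda$ acts trivially on the cohomology of the torus, we have $e(\widetilde Y^\gamma)=(x-1)^{2g}e(Y^\gamma/\Lambda)$ for every $\gamma$. Set
\[
\theta=\frac1n\Big((x-1)^{(n-1)(2g-2)}+(n-1)(1+x+\dots+x^{n-1})^{2g-2}\Big).
\]
We show that both $e_{st}(Y/\Lambda)-e(Y/\Lambda)$ and $e(Y)-e(Y/\Lambda)$ are equal to
\begin{equation}\label{eq:variant}
(n^{2g}-1)\,x^{(g-1)(n^2-n)}\,(\theta-1).
\end{equation}

\subsection{The twisted sectors}

An element $\gamma\ne0$ defines a cyclic cover $\Sigma'\to\Sigma_g$ of degree $n$. By Clifford theory, induction is a bijective morphism onto $\widetilde Y^\gamma$ from the set of free $\mathbb Z_n$-orbits in $H^1(\Sigma',\mathbb C^*)$. The fixed points of $\mathbb Z_n$ are the pull-backs from $\Sigma_g$, which form a torus of dimension $2g$. The representation $H^1(\Sigma',\mathbb Q)$ is the sum of $2g$ trivial representations and $2g-2$ copies of the reduced regular one. Hence $e(\widetilde Y^\gamma)=(x-1)^{2g}(\theta-1)$, and the codimension is $(2g-2)(n^2-n)$. Summing over $\gamma\neq0$ gives \eqref{eq:variant}.

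\subsection{The variant part}

Let $q\equiv1\pmod n$. For a connected reductive $\widetilde H\subset GL_n$ containing the scalars, put $H=\widetilde H\cap SL_n$ and
\[
\Delta(H)=D(H)+(q-1)^{1-2g}D(\widetilde H).
\]
Suppose that $\widetilde H$ is geometrically a product of at least two groups $GL_{m_i}$, acting with multiplicities $k_i$. The integers $m_ik_i$ add up to the prime $n$, so they are coprime. Hence the determinant has connected kernel on the centre of $\widetilde H$, and maps its rational points onto $\Fq^*$. It follows that $H$ is connected, and that $N(\widetilde K)=(q-1)^{2g-1}N(K)$ for every parabolic or Levi subgroup $\widetilde K$ of $\widetilde H$. Since $a(\widetilde P)=a(P)+1$, Theorem \ref{thm:rec} gives $\Delta(H)=0$.

This applies to all proper Levi subgroups. So Theorem \ref{thm:main}, for the irreducible loci of $SL_n$ and $GL_n$, gives $e(Y)-e(Y/\Lambda)=\Delta(SL_n)$.

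It also applies to $C_\xi$ when $\xi$ is neither zero nor regular, and shows that the $GL_n(\Fq)$-class of such a $\xi$ is a single $SL_n(\Fq)$-class. The regular class splits into $n$ classes, each with $D(C_\xi)=n^{2g-1}$. Its reductive centralizer in $GL_n$ has $D(\mathbb G_m)=-(q-1)^{2g-1}$. Thus \eqref{eq:Aconn} and \eqref{eq:D} give
\[
\Delta(SL_n)=N(SL_n)-(q-1)^{1-2g}N(GL_n)-(n^{2g}-1)\,q^{(g-1)(n^2-n)}.
\]

Group the characters $\chi$ of $GL_n(\Fq)$ into orbits under twisting by linear characters. A free orbit contributes nothing to the difference of the first two terms. Any other orbit has $(q-1)/n$ elements, which split into $n$ constituents on $SL_n(\Fq)$. It contributes
\[
\frac{n^{2g}-1}{n}\left(\frac{|SL_n(\Fq)|}{\chi(1)}\right)^{2g-2}.
\]
In Green's classification, these $\chi$ are those whose semisimple label has characteristic polynomial $t^n-a$, and there is one orbit for each class of $a$ modulo $n$-th powers. The ratio $|SL_n(\Fq)|/\chi(1)$ is $q^{n(n-1)/2}(q-1)^{n-1}$ for the trivial class, and $q^{n(n-1)/2}(1+\dots+q^{n-1})$ for the other $n-1$. So $\Delta(SL_n)$ is given by \eqref{eq:variant} at $x=q$, and Theorem \ref{thm:mirror} is proved. \qed

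\section{Explicit computations}

In this section $c=1$. We write $[f]=f^{2g-2}$, and $\Phi_1=x-1$, $\Phi_2=x+1$, $\Phi_3=x^2+x+1$, $\Phi_6=x^2-x+1$. For a torus $T$ we have $D(T)=\varepsilon(T)|T^F|^{2g-1}$.

\subsection{Semisimple rank one}

The character degrees of $SL_2(\Fq)$ give
\[
N(SL_2)=[x\Phi_1\Phi_2]+[\Phi_1\Phi_2]+\tfrac{x-3}2[x\Phi_1]+\tfrac{x-1}2[x\Phi_2]+2[2x\Phi_1]+2[2x\Phi_2].
\]
There are two non-zero nilpotent classes, with $d(\xi)=2$ and $C_\xi=\mathbb Z_2$. So
\begin{equation}\label{eq:DSL2}
D(SL_2)=N(SL_2)-\Phi_1[x\Phi_1]-4[2x].
\end{equation}
Theorem \ref{thm:main} gives $e(\cX SL_2)=D(SL_2)+\frac x2\big(\Phi_1[\Phi_1]+\Phi_2[\Phi_2]\big)$, which is the formula of \cite{MM}.

Similarly,
\[
N(GL_2)=\Phi_1[\Phi_1]\big([x\Phi_1\Phi_2]+[\Phi_1\Phi_2]+\tfrac{x-2}2[x\Phi_1]+\tfrac x2[x\Phi_2]\big).
\]
For $GL_2$ and its unitary form $GU_2$ there is one non-zero nilpotent class, and $C_\xi$ is the centre. We find $D(GL_2)=-\Phi_1[\Phi_1]\,\delta$ and $D(GU_2)=\Phi_2[\Phi_2]\,\delta$, where
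\[
\delta=[x\Phi_1\Phi_2]+[\Phi_1\Phi_2]+\tfrac x2\big([x\Phi_2]-[x\Phi_1]\big)-[x].
\]

\subsection{The group $G_2$}

For $q\equiv1\pmod 6$, the character degrees of $G_2(\Fq)$ \cite{CR} give
\begin{align*}
N(G_2)={}&([x^6]+1)[\Phi_1^2\Phi_2^2\Phi_3\Phi_6]+2[3x^5\Phi_1^2\Phi_2^2]+2[3x^5\Phi_3\Phi_6]\\
&+[x^5]\big([6\Phi_1^2\Phi_6]+[6\Phi_2^2\Phi_3]+[2\Phi_1^2\Phi_3]+[2\Phi_2^2\Phi_6]\big)\\
&+([x^6]+[x^3])[\Phi_1^2\Phi_2\Phi_3]+[x^5\Phi_1^2\Phi_3]+([x^6]+2[x^5]+[x^4])[\Phi_1^2\Phi_2^2]\\
&+([x^6]+[x^5])\big((x-4)[\Phi_1^2\Phi_2]+(x-1)[\Phi_1\Phi_2^2]\big)\\
&+[x^6]\Big(\tfrac{x^2-8x+19}{12}[\Phi_1^2]+\tfrac{x^2-4x+3}{12}[\Phi_2^2]+\tfrac{(x-1)^2}2[\Phi_1\Phi_2]+\tfrac{x^2+x-2}6[\Phi_3]+\tfrac{x^2-x}6[\Phi_6]\Big).
\end{align*}

\begin{thm}
For every $g\ge1$,
\begin{align*}
e(\cX G_2)={}&N(G_2)-2[x^5]N(GL_2)+\Phi_1^2[x^6\Phi_1^2]\\
&-([x^3]+[x^4])D(SL_2)-[x^5]\big(2[6]+4[3]+2[2]\big)-[x^6]\\
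&+x\big(\Phi_1[\Phi_1]+\Phi_2[\Phi_2]\big)\delta\\
&+\tfrac x{12}\Big((x+4)\Phi_1^2[\Phi_1^2]+(x-4)\Phi_2^2[\Phi_2^2]+6x\Phi_1\Phi_2[\Phi_1\Phi_2]+2\Phi_2\Phi_3[\Phi_3]+2\Phi_1\Phi_6[\Phi_6]\Big).
\end{align*}
\end{thm}

\begin{proof}
The first line is $A(G_2)$. The non-zero nilpotent orbits have dimensions $6,8,10,12$ and reductive centralizers $SL_2,SL_2,S_3,1$ \cite[Chapter 13]{Ca}. The third orbit has three rational classes, with $C_\xi^F=S_3,\mathbb Z_2,\mathbb Z_3$. So the first two lines add up to $D(G_2)$.

There are two classes of Levi subgroups isomorphic to $GL_2$. Each has $W_M=\{\pm1\}$ and $\kappa(M,\pm1)=\mp x$, which gives the third line. For the maximal torus, $\kappa$ is $x^2\pm4x$ at $w=\pm1$, is $-x^2$ at the six reflections, and is $x\Phi_2$ and $x\Phi_1$ at the rotations of orders $3$ and $6$. This gives the last line.
\end{proof}

For $g=1$ the formula reduces to $x^4+x^2+1$. This is the Serre polynomial of $(T\times T)/W$, as it should be. Setting $x=1$ for higher genus gives the following.

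\begin{cor}
For $g\ge2$ and $k=2g-2$, the Euler characteristic of $\cX G_2$ is
\[
72^k+2\cdot9^k+8^k-2\cdot6^k-4^{k+1}-3^{k+1}+2^{k+2}-1 .
\]
In genus two it equals $5262$.
\end{cor}

\begin{rem}
For $G=Sp_{2n}$, every group occurring in the formula is a product of general linear, unitary, symplectic and orthogonal groups. Their character degrees are known, so the computation can be carried out in the same way for each $n$.
\end{rem}

\end{document}
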